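\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\theoremstyle{plain}
\newtheorem{neu}{}[section]
\newtheorem{Prop}[neu]{Proposition}
\newtheorem{Lemma}[neu]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[neu]{Definition}
\newtheorem{Rmk}[neu]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\pr}{\mathrm{pr}}
\numberwithin{equation}{section}

\begin{document}
\title[Analytic aperiodic levels and coisotropic intersections]
{A real-analytic counterexample to the Hamiltonian Seifert conjecture and $C^0$ coisotropic intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

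\begin{abstract}
We study closed orbits and leafwise intersections on coisotropic submanifolds which are neither stable nor of contact type. For every $n\geq3$ we construct a proper real-analytic Hamiltonian on $\R^{2n}$ with a regular energy level, diffeomorphic to a sphere, that carries no periodic orbit. In the positive direction, we show that in rational symplectic manifolds Moser's theorem on leafwise intersections needs only $C^0$-smallness of the Hamiltonian diffeomorphism. The same argument proves the Weinstein conjecture, in all dimensions, for uniformly rigid Reeb flows.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

A closed coisotropic submanifold poses two existence problems. One asks for closed orbits tangent to its characteristic foliation. The other asks for points which a small Hamiltonian diffeomorphism moves along their own leaf. Kang \cite{Ka} treated both by Rabinowitz Floer theory, the first for displaceable stable submanifolds and the second for submanifolds of contact type. These hypotheses cannot simply be deleted, see subsection \ref{history}, and we ask what can take their place. Our main result says that real-analyticity cannot. We then show that smallness of a single map in the $C^0$-topology can.

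\medskip
\noindent\textbf{Assumptions on manifolds.}
\begin{itemize}
\item $(M,\om)$ is a connected symplectic manifold of dimension $2n$ with a fixed Riemannian metric.
\item $\Sigma\subset M$ is a closed connected coisotropic submanifold of codimension $k\geq1$. We write $\om_\Sigma=\om|_\Sigma$ and denote by $\FF$ the foliation tangent to $\ker\om_\Sigma$.
\end{itemize}

\noindent\textbf{Convention and Notations.}
\begin{itemize}
\item Analytic means real-analytic.
\item $d$ is the Riemannian distance and $d_\FF$ is the distance inside the leaves of $\FF$.
\item $\Ham_c(M,\om)$ consists of the time one maps of compactly supported Hamiltonians.
\item Cohomology has coefficients in $\Z/2$ unless stated otherwise. The Betti numbers are $b_j$, and $\cl(\Sigma)$ is the largest number of classes of positive degree with nonzero product.
\item A closed 2-form is \emph{rational} if its integrals over integral 2-cycles form a discrete subgroup of $\R$. Exact forms are rational.
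\end{itemize}

Suppose that $T\FF$ is framed by commuting vector fields $R_1,\dots,R_k$. This happens if $\Sigma$ is stable, or is a regular fiber of Poisson-commuting Hamiltonians. Following Bolle \cite{Bo}, the closed orbit problem asks for nonconstant solutions $v:\R/\Z\to\Sigma$ of
\begin{equation}\tag{Bo}\label{Bo}
\p_tv=\sum_{i=1}^k\eta_iR_i(v),\qquad \eta\in\R^k.
\end{equation}

\subsection{The analytic closed orbit problem}
The Hamiltonian Seifert conjecture is the question whether every compact regular energy level in $\R^{2n}$ carries a periodic orbit. The smooth counterexamples are made by inserting compactly supported plugs, which is impossible for analytic functions. Nevertheless the answer remains negative.

\medskip
\noindent\textbf{Theorem A.} \textit{For every $n\geq3$ there is a proper analytic function $H:\R^{2n}\to\R$ such that $0$ is a regular value, $H^{-1}(0)$ is diffeomorphic to $S^{2n-1}$, and the Hamiltonian flow of $H$ has no periodic orbit on $H^{-1}(0)$. This level can be chosen in any neighborhood of the unit sphere.}

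\medskip
Taking products, we see that analyticity cannot replace stability in \cite[Theorem D]{Ka} in any codimension.

\medskip
\noindent\textbf{Corollary A.} \textit{For $n\geq3k$ there are $k$ Poisson-commuting analytic Hamiltonians on $\R^{2n}$ with a compact, hence displaceable, regular fiber on which \eqref{Bo} has only constant solutions.}

\medskip
The reason behind Theorem A is that only the regularity transverse to the leaves matters.

\begin{Def}
$\Sigma$ is \emph{transversely analytic} if it is covered by open sets $U_i$ carrying smooth submersions $p_i:U_i\to\R^{2n-2k}$ such that
\begin{enumerate}
\item $\om_\Sigma=p_i^*\sigma_i$ on $U_i$ for an analytic 2-form $\sigma_i$;
\item near each point of $U_i\cap U_j$ we have $p_j=h\circ p_i$ for an analytic local diffeomorphism $h$.
\end{enumerate}
\end{Def}

\noindent\textbf{Theorem B.} \textit{Let $\Sigma\subset\R^{2n}$ be transversely analytic. Then there are smooth embeddings $j:\Sigma\to\R^{2n}$, arbitrarily $C^1$-close to the inclusion, such that $j^*\om=\om_\Sigma$ and $j(\Sigma)$ is an analytic submanifold.}

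\subsection{Leafwise intersections}
For a smooth map $\iota:\Sigma\to M$ and $\rho>0$ we set
\[
\Fix_\rho(\iota):=\{x\in\Sigma\mid\iota(x)\in\Sigma,\ d_\FF(x,\iota(x))<\rho\}.
\]
For small $\rho$ and $x\in\Fix_\rho(\iota)$, let $\hol$ be the linear holonomy along the short leafwise path from $x$ to $\iota(x)$, and put
\[
K_x:=\{\xi\in T_x\Sigma\mid d\iota(\xi)\in T\Sigma\ \text{ and }\ d\iota(\xi)\equiv\hol(\xi)\bmod T\FF\}.
\]
We call $x$ \emph{nondegenerate} if $K_x=0$.

\medskip
\noindent\textbf{Theorem C.} \textit{For every sufficiently small $\rho>0$ there is $\epsilon>0$ with the following property. Let $\phi\in\Ham_c(M,\om)$ and assume one of the following.}
\begin{enumerate}
\item \textit{$\om$ is rational and $d(x,\phi(x))<\epsilon$ for all $x\in\Sigma$.}
\item \textit{$\om(\pi_2(M))$ is discrete, $M$ has positive injectivity radius, and $d(x,\phi(x))<\epsilon$ for all $x\in M$.}
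\end{enumerate}
\textit{Then $\Fix_\rho(\phi|_\Sigma)$ has at least $\cl(\Sigma)+1$ points. If all of them are nondegenerate, it has at least $\sum_jb_j(\Sigma)$ points.}

\medskip
Nothing is assumed about the foliation $\FF$ or about an isotopy generating $\phi$. The second case includes the symplectically aspherical manifolds considered in \cite{Ka}.

\subsection{Closed orbits of rigid flows}
The argument for Theorem C involves only one map, so it applies to the time $T$ map of the characteristic flow itself. Let $\sigma$ be a rational closed 2-form on a closed connected Riemannian manifold $\Sigma$. Assume that $\ker\sigma$ is framed by commuting vector fields $R_1,\dots,R_k$, and let $\Phi^\eta$, $\eta\in\R^k$, be the action they generate.

\medskip
\noindent\textbf{Theorem D.} \textit{There is $\epsilon>0$ such that the following holds whenever some $\Phi^\eta$ with $|\eta|\geq1$ moves every point by less than $\epsilon$.}
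\begin{enumerate}
\item \textit{Equation \eqref{Bo} has a nonconstant solution.}
\item \textit{If $k=1$ and $\dim\Sigma\geq3$, there are at least two geometrically distinct closed orbits.}
\item \textit{If $k=1$ and all closed orbits, including iterates, are nondegenerate, the number of geometrically distinct ones is at least}
\[
\sum_j\max\{0,\,b_j-b_{j-1}+\dots\pm b_0\}.
\]
\textit{For a $\Z/2$-homology sphere of dimension $2n-1$ this number is $n$.}
\end{enumerate}

A flow is \emph{uniformly rigid} if $\Phi^{T_j}\to\mathrm{id}$ uniformly for some sequence $T_j\to\infty$.

\medskip
\noindent\textbf{Corollary D.} \textit{Every uniformly rigid Reeb flow on a closed contact manifold has a closed orbit. Moreover, if $k=1$ and $\Phi$ has no closed orbit, there is $c>0$ such that}
\[
\max_{0\leq t\leq T}\|d\Phi^t\|\geq c\,(\log T)^{1/\dim\Sigma}\qquad\textit{for all }T\geq1.
\]

\begin{Rmk}
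Rationality is necessary in Theorem D, as Zehnder's irrational flows on tori show \cite{Ze}. Irrational ellipsoids show that the bound $n$ is sharp.
\end{Rmk}

\begin{Rmk}
Several natural questions are not settled here. Theorem A says nothing about $\R^4$ or about polynomial Hamiltonians. We do not prove Theorem C when $\om(\pi_2(M))$ is dense. Theorem D concerns a special class of flows and does not approach the Weinstein conjecture in general.
\end{Rmk}

\subsection{History and related results}\label{history}
Almost every level of a proper Hamiltonian on $\R^{2n}$ carries a periodic orbit, by work of Hofer, Zehnder and Struwe, see \cite{HZ}. Smooth levels without periodic orbits were constructed by Ginzburg \cite{Gi1,Gi2}, Herman \cite{He} and Kerman \cite{Ke}, using symplectic versions of Wilson's plug \cite{Wi}. Ginzburg and G\"urel \cite{GG1} gave a $C^2$ example in $\R^4$. We know of no earlier analytic example. The plug of Section \ref{plug} is of this known type, and what we add is that it can be made transversely analytic. For flows without a symplectic structure, analytic plugs were constructed by G.~and K.~Kuperberg \cite{KK}. Step 1 in Section \ref{analytic} uses Haefliger's graph of a foliation \cite{Ha}.

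Moser \cite{Mo} and Banyaga \cite{Ba} found leafwise intersections for $C^1$-small maps. For Hofer-small maps there are results under contact type hypotheses \cite{Ho,Gi3,AF,Ka}, and counterexamples without them \cite{Gi3,GG2}. The work closest to Theorem C is that of Ziltener \cite{Zi}. He proved the same lower bounds, in any symplectic manifold, when the whole Hamiltonian \emph{isotopy} stays $C^0$-small on $\Sigma$. The manifold $W$ in Section \ref{model} is his construction. We dispense with the isotopy by using the theory of nearby Lagrangians. Our treatment of the flux follows ideas of Lalonde, McDuff and Polterovich \cite{LMP}.

The Weinstein conjecture in dimension three is due to Taubes \cite{Ta}. In higher dimensions, Theorem D is related to results on perturbations of periodic flows \cite{We} and on isometric Reeb flows \cite{Ru}. If $\Phi^\eta$ is $C^1$-close to the identity, it can be obtained by Moser's method; here no bound on derivatives is assumed. For the existence of $n$ closed orbits under dynamical convexity, see \cite{CGG}.

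\section{Transversely analytic coisotropic submanifolds}\label{analytic}

We use the following classical results of Whitney, Morrey and Grauert, see \cite{Gr} and \cite[Chapter 2.5]{Hi}. Every smooth manifold has a compatible analytic structure. Every analytic manifold has an analytic Riemannian metric. Every smooth map from a closed analytic manifold to an analytic manifold is a $C^\infty$-limit of analytic maps.

\medskip
\noindent\textbf{Proof of Theorem B.} Fix any analytic structure on $\Sigma$ compatible with its smooth structure.

\smallskip
\noindent\textbf{Step 1.} There are diffeomorphisms $\psi$ of $\Sigma$, arbitrarily $C^1$-close to the identity, such that $\psi^*\om_\Sigma$ is analytic.

\smallskip
Let $E\subset T\Sigma$ be a smooth complement to $T\FF$. Let $\EE\subset E$ be the open disc bundle of radius $\rho$, and define
\[
e:\EE\to\Sigma,\qquad e(x,v)=\exp_xv .
\]
For small $\rho$ the restriction of $e$ to each fiber is an immersion transverse to $\FF$. Comparing ranks shows $\ker dp_i=T\FF$. Hence
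\[
e^{-1}(U_i)\to\Sigma\times\R^{2n-2k},\qquad (x,v)\mapsto\big(x,p_i(e(x,v))\big)
\]
is a local diffeomorphism. Any two of these maps differ locally by a map $(x,z)\mapsto(x,h(z))$ with $h$ analytic. They therefore define an analytic structure on the smooth manifold $\EE$. In these charts $e^*\om_\Sigma$ is the pullback of $\sigma_i$ under the second projection. So $e^*\om_\Sigma$ is analytic, although $e$ need not be.

The zero section $\Sigma\to\EE$ is smooth. Approximate it by an analytic map $s:\Sigma\to\EE$. Then $\psi:=e\circ s$ is $C^1$-close to the identity, so it is a diffeomorphism. The form $\psi^*\om_\Sigma=s^*(e^*\om_\Sigma)$ is analytic.

\smallskip
\noindent\textbf{Step 2.} Put $\sigma=\psi^*\om_\Sigma$ and regard $\psi$ as an embedding into $\R^{2n}$. Then $\psi$ is a $C^1$-limit of analytic embeddings which pull $\om$ back to $\sigma$.

\smallskip
Choose analytic embeddings $j_\nu\to\psi$ in $C^\infty$. The forms $\gamma_\nu=j_\nu^*\om-\sigma$ are exact, analytic, and tend to zero in $C^\infty$. Let $G$ be the Green operator of an analytic metric on $\Sigma$, and set $\beta_\nu=d^*G\gamma_\nu$. Then $d\beta_\nu=\gamma_\nu$ and $\beta_\nu\to0$ in $C^\infty$. Since $\Delta\beta_\nu=d^*\gamma_\nu$, the form $\beta_\nu$ is analytic by elliptic regularity \cite{MN}.

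For large $\nu$ the submanifolds $j_\nu(\Sigma)$ have normal tubular neighborhoods of a common radius. The projections $\pi_\nu$ of these neighborhoods to $\Sigma$ are analytic, satisfy $\pi_\nu\circ j_\nu=\mathrm{id}$, and have derivatives of each order bounded uniformly in $\nu$. Put
\[
\alpha_\nu=\pi_\nu^*\beta_\nu,\qquad\om_u=\om-u\,d\alpha_\nu,\qquad u\in[0,1].
\]
For large $\nu$ the forms $\om_u$ are symplectic. The vector field $Y_u$ defined by $i_{Y_u}\om_u=\alpha_\nu$ is analytic, also in $u$, and is $C^1$-small. Its flow $f_u$ is analytic and satisfies $f_u^*\om_u=\om$. The inverse $f_1^{-1}$ is defined near $j_\nu(\Sigma)$ and is $C^1$-close to the identity there. The analytic embedding $\tilde\jmath=f_1^{-1}\circ j_\nu$ satisfies
\[
\tilde\jmath^{\,*}\om=j_\nu^*\om_1=j_\nu^*\om-\gamma_\nu=\sigma .
\]
This proves Step 2. The embedding $j=\tilde\jmath\circ\psi^{-1}$ has the properties stated in the theorem. \hfill$\square$

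\section{A transversely analytic plug}\label{plug}

\subsection{Construction}
Let $m=n-1\geq2$. Let $T^m=\R^m/\Gamma$, where the lattice $\Gamma$ meets the first coordinate axis only in $0$, and let $B\subset\R^m$ be an open ball centered at $0$. We work in
\begin{equation}\label{box}
T^m\times B\times(-3,3)\times(-r,r)\ni(\theta,\mu,t,\tau),\qquad
\om=\sum_id\mu_i\wedge d\theta_i+d\tau\wedge dt .
\end{equation}

Choose a smooth nonincreasing function $\chi:[0,\infty)\to[0,1]$ such that $\chi(s)=1-cs$ near $0$ for some $c>0$, and such that $\chi(|y|^2)$ has compact support in $B$. Put
\[
u(y)=y_1\chi(|y|^2).
\]
Then $u$ is a polynomial near $0$, $u(0)=0$ and $du(0)=dy_1$. Moreover $\p_1u\leq\chi(|y|^2)<1$ for $y\neq0$.

Choose an even smooth function $\beta:\R\to[0,1]$ with support in $(-2,2)$ which equals $1$ on $[-\frac32,\frac32]$. For a small $\kappa>0$ set
\[
A(y,t)=y_1-\beta(t)e^{-(t^2-1)^2}u(y),\qquad S(y,t)=\kappa\,t\,\beta(t)\,u(y),
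\]
and define a map from $T^m\times B\times(-3,3)$ to \eqref{box} by
\[
J(\theta,y,t)=\big(\theta,\ (A(y,t),y_2,\dots,y_m),\ t,\ S(y,t)\big).
\]

We have $\p_1A\geq0$, with equality only at $(y,t)=(0,\pm1)$. Hence $(y,t)\mapsto(\mu,t)$ is a homeomorphism of $B\times(-3,3)$. It is the identity outside a compact set and a diffeomorphism away from these two points, and $\mu=0$ exactly when $y=0$. At the two points,
\[
dJ(\p_{y_1})=\pm\kappa\,\p_\tau,\qquad dJ(\p_{y_i})=\p_{\mu_i}\quad(i\geq2),\qquad dJ(\p_t)=\p_t .
\]
So $J$ is an embedding. Its image $\Pi$ is a smooth hypersurface which agrees with $\{\tau=0\}$ outside a compact set.

Along the tori $T_\pm=\Pi\cap\{\mu=0,\ t=\pm1\}$ the tangent space of $\Pi$ is $\ker d\mu_1$, so the characteristic direction is $\p_{\theta_1}$. Thus $T_\pm$ are invariant and, by the choice of $\Gamma$, contain no closed characteristic.

Away from $T_\pm$ the hypersurface $\Pi$ is a graph $\tau=K(\mu,t)$. The function $K$ is odd in $t$, because $A$ is even and $S$ is odd. There
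\[
\om_\Pi=\sum_id\mu_i\wedge(d\theta_i+\p_{\mu_i}K\,dt),
\]
and the characteristics are the solutions of
\begin{equation}\label{char}
\frac{d\mu}{dt}=0,\qquad\frac{d\theta}{dt}=-\p_\mu K(\mu,t).
\end{equation}

\begin{Lemma}\label{dynamics}
A characteristic of $\Pi$ with $\mu\neq0$ runs from $t=-2$ to $t=2$, and has the same coordinates $(\theta,\mu)$ at both ends. A characteristic with $\mu=0$ is not closed and remains in a compact subset of $\Pi$ in at least one direction.
\end{Lemma}
\begin{proof}
The first assertion follows from \eqref{char}, since $\int_{-2}^2\p_\mu K\,dt=0$. For the second we may assume that the characteristic is not contained in $T_\pm$. Then $t$ is strictly monotone along it. Followed towards the nearer of the values $t=\pm1$, it never reaches that value, because $T_\pm$ are invariant.
\end{proof}

\subsection{Analytic first integrals}
Let $Z=\Pi\cap\{\mu=0,\ |t|\leq1\}$. On $\Pi\cap(\{\mu\neq0\}\cup\{\pm t>1\})$ define
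\[
P^\pm(\theta,\mu,t)=\Big(\theta+\int_{\pm2}^t\p_\mu K(\mu,s)\,ds,\ \mu\Big).
\]
These two maps agree where $\mu\neq0$, again because $K$ is odd in $t$. Together they define a submersion
\[
P:\Pi\setminus Z\to T^m\times B,\qquad P^*\Big(\sum_id\mu_i\wedge d\theta_i\Big)=\om_\Pi ,
\]
which equals $(\theta,\mu)$ outside a compact subset of $\Pi$.

Choose $r_1>0$ so small that, for every $t$, the condition $|\mu|<r_1$ forces $y$ to lie in an open ball on which $u$ is a polynomial. Then $J$ is analytic over
\[
V=\Pi\cap\{|\mu|<r_1,\ |t|<\tfrac32\}.
\]
So $V$ is an analytic hypersurface, and it is a neighborhood of $Z$ in $\Pi$.

\begin{Lemma}\label{Panalytic}
The map $P$ is analytic on $V\setminus Z$.
\end{Lemma}
\begin{proof}
On $V\setminus T_\pm$ the functions $(\theta,\mu,t)$ are analytic coordinates and $K$ is analytic. Split the integral defining $P^\pm$ at $s=\pm\frac54$. The part from $\pm\frac54$ to $t$ runs inside the region where $K$ is analytic, so it is analytic in $(\mu,t)$.

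For $\frac54\leq|s|\leq2$ and $|\mu|<r_1$, the functions $A$ and $S$ are polynomials in $y$ with coefficients smooth in $s$, and $\p_1A>0$. By the holomorphic inverse function theorem and compactness, near each $\mu$ the functions $K(\cdot,s)$ extend holomorphically to a complex neighborhood independent of $s$, and depend continuously on $s$. Hence the part from $\pm2$ to $\pm\frac54$ is analytic in $\mu$.
\end{proof}

\subsection{Proof of Theorem A}
Let $\Sigma_0=\{\sum a_i|z_i|^2=1\}\subset\R^{2n}$ with rationally independent $a_i$ close to $1$. It has exactly $n$ closed characteristics.

\smallskip
\noindent\textbf{Step 1.} There is a transversely analytic sphere $\Sigma$, arbitrarily $C^0$-close to $\Sigma_0$, without closed characteristics.

\smallskip
Near a point of a closed characteristic choose analytic Darboux coordinates $(z,t,\tau)\in\R^{2m}\times\R^2$, centered at that point, in which $\Sigma_0=\{\tau=0\}$. In the $z$-space take a small product of $m$ circles passing through $0$, and use its action-angle coordinates. After a linear symplectic change of these coordinates and a symplectic rescaling of $(t,\tau)$, we obtain an analytic chart of the form \eqref{box}. In it the closed characteristic passes through $\{\mu=0\}$. Here we use $m\geq2$ to arrange the condition on $\Gamma$. Choose $n$ small disjoint charts of this kind, one for each closed characteristic. In each of them replace $\{\tau=0\}$ by $\Pi$, and call the result $\Sigma$.

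Suppose that $\Sigma$ has a closed characteristic. By Lemma \ref{dynamics} it misses $\{\mu=0\}$ in every chart, and it leaves each plug with the coordinates $(\theta,\mu)$ with which it entered. Replace its passages through the plugs by segments parallel to the $t$-axis. This gives a closed characteristic of $\Sigma_0$ which misses $\{\mu=0\}$ in every chart, a contradiction.

To see that $\Sigma$ is transversely analytic, we use three kinds of submersions.
\begin{enumerate}
\item On $V$, the transverse coordinates of analytic flow boxes of the analytic hypersurface $V$.
\item On $\Pi\setminus Z$, the map $P$, composed with local angle coordinates.
\item On the part of $\Sigma$ lying outside a large compact subset of each plug, the transverse coordinates of analytic flow boxes of $\Sigma_0$.
\end{enumerate}
In each case $\om_\Sigma$ is the pullback of an analytic form. We choose the compact subsets to contain $V$ and the set where $P\neq(\theta,\mu)$, so the first and third kinds do not overlap. Two analytic submersions with the same fibers differ locally by an analytic diffeomorphism. Hence the first and second kinds are compatible by Lemma \ref{Panalytic}. The second and third are compatible because $P=(\theta,\mu)$ on their overlap.

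\smallskip
\noindent\textbf{Step 2.} End of the proof.

\smallskip
By Theorem B there is an analytic hypersurface $\Sigma'=j(\Sigma)$ close to $\Sigma$ with $j^*\om=\om_\Sigma$. The diffeomorphism $j$ maps characteristics to characteristics, so $\Sigma'$ is a sphere without closed characteristics.

Cover $\R^{2n}$ by open sets carrying analytic functions $H_a$ which are negative inside $\Sigma'$, positive outside, and have $dH_a\neq0$ along $\Sigma'$. The quotients $H_a/H_b$ are positive analytic functions, and their logarithms form a cocycle. The first cohomology of $\R^{2n}$ with coefficients in the sheaf of analytic functions vanishes \cite{Ca}. Thus $\log(H_a/H_b)=g_a-g_b$ with $g_a$ analytic, and the functions $e^{-g_a}H_a$ define a global analytic function with regular zero set $\Sigma'$. Multiplying it by a sufficiently fast growing positive entire function of $|z|^2$ makes it proper. This is the required $H$. \hfill$\square$

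\medskip
\noindent\textbf{Proof of Corollary A.} Write $n=n_1+\dots+n_k$ with all $n_i\geq3$, and let $H_i$ be given by Theorem A on the factor $\R^{2n_i}$. On the common zero set, a solution of \eqref{Bo} with $\eta_i\neq0$ would project to a periodic orbit of $H_i$. \hfill$\square$

\section{A Lagrangian model for nearby embeddings}\label{model}

\subsection{Exact Lagrangian submanifolds}
Let $N$ be a closed connected manifold, identified with the zero section of $(T^*N,d\lambda)$. Let $L\subset T^*N$ be a closed connected exact Lagrangian submanifold. We use three theorems.
\begin{itemize}
\item[(L1)] $L$ has vanishing Maslov class, and the graded Floer cohomology $HF^*(N,L)$ is isomorphic to $H^*(N)$ up to a shift \cite{FSS,Ab,Kr}.
\item[(L2)] There is a Lipschitz function $f$ on $N$ with $df(q)\in L$ for almost every $q$ \cite{AOS}.
\item[(L3)] There is a bounded complex of sheaves $F$ on $N\times\R$ whose microsupport, outside the zero section, is the cone in $\{\tau>0\}$ over a Legendrian lift of $L$. It vanishes for $t\ll0$ and is the constant sheaf $\Z/2$ for $t\gg0$ \cite[Parts 12 and 13]{Gu}. Here $\tau$ is dual to the coordinate $t$ on $\R$.
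\end{itemize}

The following consequence of (L3) is the usual Lusternik--Schnirelmann argument.

\begin{Lemma}\label{LS}
Suppose that $L\cap N$ is a disjoint union of $\ell\geq0$ closed connected submanifolds of dimension at most $a$. Then $\ell\geq1$, and every product of $\ell$ classes in $H^*(N)$ of degree greater than $a$ vanishes.
\end{Lemma}
\begin{proof}
Consider the $H^*(N)$-modules $V_b=H^*(N\times(-\infty,b);F)$. They vanish for $b\ll0$. Since the microsupport lies in $\{\tau\geq0\}$, sections of $F$ propagate in the direction of decreasing $t$ \cite[Section 5.2]{KS}. Hence $V_b\cong H^*(N)$ for $b\gg0$.

The covector $dt$ belongs to the microsupport only over the lift of $L\cap N$. The function $t$ is constant on each component of this lift, so it takes at most $\ell$ values $c$ there. By the microlocal Morse lemma \cite[Section 5.4]{KS}, $V_b$ changes only at these values. In particular $\ell\geq1$. For each such $c$ and small $\delta>0$ there is an exact sequence of modules
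\[
H^*(N;G_c)\to V_{c+\delta}\to V_{c-\delta},\qquad G_c=(R\Gamma_{\{t\geq c\}}F)|_{t=c}.
\]
The complex $G_c$ is supported on $L\cap N$. Classes of degree greater than $a$ therefore annihilate $H^*(N;G_c)$. By induction on the values $c$, a product of $\ell$ such classes annihilates $H^*(N)$, and so it is zero.
\end{proof}

\subsection{The model}
We call an embedding $\iota:\Sigma\to M$ \emph{presymplectic} if $\iota^*\om=\om_\Sigma$, and we write $d(\iota)=\max_xd(x,\iota(x))$. If $d(\iota)$ is small, the short geodesics from $x$ to $\iota(x)$ sweep out a cylinder over each loop $c$ in $\Sigma$. Denote its symplectic area by $\fl(\iota)(c)$. By Stokes' theorem this defines a class $\fl(\iota)\in H^1(\Sigma;\R)$, the \emph{local flux}.

Any two homotopies with the same ends and sufficiently short tracks are homotopic relative to their ends, by linear interpolation in exponential charts. So any such homotopy may be used to compute the integral of a closed 2-form.

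\begin{Prop}\label{key}
There is $\rho_0>0$ such that for all $\rho\in(0,\rho_0]$ and $\delta>0$ there is $\epsilon>0$ with the following property. Every presymplectic embedding $\iota$ with $d(\iota)<\epsilon$ determines a Lagrangian embedding $\hat\iota:\Sigma\to T^*\Sigma$ such that
\begin{enumerate}
\item $\hat\iota$ is homotopic to the zero section and lies in the disc bundle of radius $\delta$;
\item $[\hat\iota^*\lambda]=\fl(\iota)$;
\item $\hat\iota(x)$ lies on the zero section if and only if $x\in\Fix_\rho(\iota)$;
\item for such $x$, the vector $d\hat\iota(\xi)$ is tangent to the zero section if and only if $\xi\in K_x$.
\end{enumerate}
\end{Prop}
\begin{proof}
\textbf{Step 1: the symplectic manifold $W$.} Let $r:U\to\Sigma$ be a tubular neighborhood retraction and let $E$ be a complement to $T\FF$ in $T\Sigma$. On $W=r^*E$, with projection $\pr:W\to U$, put
\[
e(z,v)=\exp_{r(z)}v\in\Sigma,\qquad\Omega=\pr^*\om-e^*\om_\Sigma .
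\]
At $(x,0)$ with $x\in\Sigma$ we have $TW=T_xM\oplus E_x$. Let $\pi_E$ be the projection along $T\FF$. The linear automorphism $(\xi,v)\mapsto(\xi,v+\pi_E\,dr(\xi))$ identifies $\Omega$ with $\om\oplus(-\om_\Sigma|_E)$. So $\Omega$ is symplectic near $\Sigma$. It vanishes on $\Sigma$, and $\dim W=2\dim\Sigma$. By Weinstein's theorem we may identify a neighborhood of $\Sigma$ in $W$ with a neighborhood of the zero section in $T^*\Sigma$.

\smallskip
\noindent\textbf{Step 2: the embedding.} Let $\exp^\FF$ be the exponential map of the leaves. For $y\in\Sigma$, $v\in E_y$ and $w\in T_{\exp_yv}\FF$ set
\[
\Theta(y,v,w)=\big(y,\exp^\FF_{\exp_yv}w\big).
\]
By the inverse function theorem there is $\rho_0>0$ such that $\Theta$ maps $\{|v|,|w|<\rho_0\}$ diffeomorphically onto a neighborhood of the diagonal in $\Sigma\times\Sigma$. For small $d(\iota)$ we can therefore write
\[
\big(r(\iota(x)),x\big)=\Theta\big(r(\iota(x)),v(x),w(x)\big).
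\]
The maps $v$ and $w$ are smooth, and they tend uniformly to zero with $d(\iota)$. Define
\[
\hat\iota(x)=(\iota(x),v(x))\in W,\qquad h=e\circ\hat\iota .
\]
Since $\pr\circ\hat\iota=\iota$, the map $\hat\iota$ is an embedding. It is uniformly close to the inclusion of $\Sigma$, which gives (1).

The homotopy $h_s(x)=\exp^\FF_{h(x)}(sw(x))$ joins $h$ to the identity along the leaves. Therefore $h^*\om_\Sigma=\om_\Sigma$, and the cylinders swept out by $h_s$ have zero area. In particular
\[
\hat\iota^*\Omega=\iota^*\om-h^*\om_\Sigma=0 .
\]

\noindent\textbf{Step 3: the remaining properties.} Let $c$ be a loop in $\Sigma$ and let $C$ be a short cylinder in $W$ from $c$ to $\hat\iota(c)$. Then
\[
\int_{\hat\iota(c)}\lambda=\int_{\pr(C)}\om-\int_{e(C)}\om_\Sigma .
\]
The first term is $\fl(\iota)(c)$. The second can be computed with the homotopy $h_s$, so it vanishes. This proves (2).

The point $\hat\iota(x)$ lies on $\Sigma$ if and only if $\iota(x)\in\Sigma$ and $v(x)=0$. In that case $d_\FF(x,\iota(x))\leq|w(x)|<\rho$. Conversely, if $x\in\Fix_\rho(\iota)$, then $x=\exp^\FF_{\iota(x)}w$ with $|w|<\rho_0$, and the injectivity of $\Theta$ gives $v(x)=0$. This proves (3).

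At such a point, $d\hat\iota(\xi)$ is tangent to $\Sigma$ if and only if $d\iota(\xi)\in T\Sigma$ and the vertical derivative $\nabla_\xi v\in E$ vanishes. If $d\iota(\xi)\in T\Sigma$, then $dh(\xi)=d\iota(\xi)+\nabla_\xi v$. Since $h_s$ is leafwise, $dh(\xi)\equiv\hol(\xi)$ modulo $T\FF$. This proves (4).
\end{proof}

\begin{Lemma}\label{flux}
Let $G\subset\R$ be a discrete subgroup. There is $\epsilon>0$ such that, if $d(\iota)<\epsilon$ and $\fl(\iota)(c)\in G$ for all loops $c$, then $\fl(\iota)=0$. In particular $\hat\iota(\Sigma)$ is exact.
\end{Lemma}
\begin{proof}
Let $\alpha$ be a closed 1-form representing $\fl(\iota)$. By (1) and (2) of Proposition \ref{key}, the fiberwise translate of $\hat\iota(\Sigma)$ by $-\alpha$ is exact. By (L2) there is a Lipschitz function $f$ with $|df+\alpha|\leq\delta$ almost everywhere. A primitive of $df+\alpha$ on the universal cover is then $\delta$-Lipschitz. Hence
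\[
|\fl(\iota)(c)|\leq\delta\cdot\mathrm{length}(c).
\]
Apply this to finitely many loops generating $H_1(\Sigma;\Z)$. For small $\delta$ all these values lie in $G$ and are closer to $0$ than any nonzero element of $G$.
\end{proof}

\section{Leafwise intersections and closed orbits}

\subsection{Proof of Theorem C}
Let $\phi^t$ be a compactly supported Hamiltonian isotopy ending at $\phi$, and put $\iota=\phi|_\Sigma$. Let $\ell_x$ be the loop which follows $\phi^t(x)$ and returns to $x$ along the short geodesic. As $x$ runs through a loop $c$ in $\Sigma$, the loops $\ell_x$ sweep out a torus. A Hamiltonian isotopy sweeps out zero area, so this torus has area $\pm\fl(\iota)(c)$. In case (1) the values of $\fl(\iota)$ therefore lie in the discrete group of periods of $\om$.

In case (2) the loops $\ell_x$ are defined for all $x\in M$ and depend continuously on $x$. One of them is contractible. If $M$ is not compact, take $x$ outside the support of the isotopy. If $M$ is closed, take a fixed point with contractible orbit, which exists by \cite{FO,LT}. Since $M$ is connected, all $\ell_x$ are contractible. The area of the torus then lies in the discrete group $\om(\pi_2(M))$.

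In both cases Lemma \ref{flux} shows that $L=\hat\iota(\Sigma)$ is exact when $\epsilon$ is small. By Proposition \ref{key}, the points of $\Fix_\rho(\iota)$ correspond to the intersections of $L$ with the zero section, and nondegenerate points correspond to transverse intersections. If there are finitely many, Lemma \ref{LS} with $a=0$ gives the first bound. The second follows from (L1). \hfill$\square$

\subsection{Proof of Theorem D}
By Gotay's theorem \cite{Go}, $(\Sigma,\sigma)$ is a coisotropic submanifold of a symplectic manifold $M$ which deformation retracts onto it. The symplectic form of $M$ is then rational. Changing the metric only changes $\epsilon$, so we may assume that $R_1,\dots,R_k$ are orthonormal. Then
\[
d_\FF(x,y)=\min\{|s|\mid y=\Phi^s(x)\}
\]
for $x$ and $y$ on the same leaf. Fix $\rho<\min\{1,\rho_0\}$.

The map $\iota=\Phi^\eta$ is a presymplectic embedding, since the $R_i$ lie in $\ker\sigma$. For the same reason the isotopy $\Phi^{t\eta}$, $t\in[0,1]$, sweeps out zero area over each loop $c$. Closing this cylinder up by short geodesics shows that $\fl(\iota)(c)$ is a period of the symplectic form. By Lemma \ref{flux}, $L=\hat\iota(\Sigma)$ is exact when $\epsilon$ is small. Its intersection with the zero section corresponds to the invariant set
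\[
\Fix_\rho(\iota)=\{x\mid\Phi^{\eta-s}(x)=x\text{ for some }|s|<\rho\}.
\]
This set is not empty, by (L1). Since $|\eta|\geq1>\rho$, each of its points gives a nonconstant solution $t\mapsto\Phi^{t(\eta-s)}(x)$ of \eqref{Bo}. This proves (1).

Now let $k=1$. Then $\Fix_\rho(\iota)$ is a union of closed orbits, and we may assume that there are finitely many. If there were only one, Lemma \ref{LS} with $a=1$ would force the top degree class of $\Sigma$ to vanish. This proves (2).

For (3), note that $K_x$ consists of the vectors fixed by $d\Phi^{\eta-s}$ modulo $R_1$. Nondegeneracy gives $K_x=\R R_1$. Thus $L$ meets the zero section cleanly, along one circle for each closed orbit $\gamma$ in $\Fix_\rho(\iota)$. A small Hamiltonian perturbation replaces each circle by two transverse intersection points of consecutive degrees $m_\gamma$ and $m_\gamma+1$, see \cite{Po}. After shifting degrees, (L1) gives
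\[
(1+t)\sum_\gamma t^{m_\gamma}=\sum_jb_jt^j+(1+t)Q(t),
\]
where $Q$ is a Laurent polynomial with nonnegative coefficients. Dividing by $1+t$, we see that the number of $\gamma$ with $m_\gamma=j$ is at least $b_j-b_{j-1}+\dots\pm b_0$. For a $\Z/2$-homology sphere of dimension $2n-1$ this alternating sum equals $1$ for $j=0,2,\dots,2n-2$ and is at most $0$ otherwise. \hfill$\square$

\medskip
\noindent\textbf{Proof of Corollary D.} For a contact form $\alpha$, the first assertion is Theorem D with $\sigma=d\alpha$.

For the second, let $\Lambda=\max_{0\leq t\leq T}\|d\Phi^t\|\geq1$ and let $\epsilon$ be as in Theorem D. The maps $\Phi^i$, for integers $0\leq i\leq T$, are $\Lambda$-Lipschitz. They are pairwise at uniform distance at least $\epsilon$, because otherwise some $\Phi^{j-i}$ with $j>i$ would satisfy the hypothesis of Theorem D.

Partition $\Sigma$ into $N_0$ sets of diameter less than $\epsilon/4$. Choose an $\epsilon/(4\Lambda)$-dense subset with at most $C\Lambda^{\dim\Sigma}$ points, where $C$ does not depend on $T$. If two of our maps sent each of these points into the same member of the partition, they would be at distance less than $\epsilon$. Hence
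\[
T\leq N_0^{\,C\Lambda^{\dim\Sigma}},
\]
which is the claimed bound. \hfill$\square$

\end{document}
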